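\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\DM}{\operatorname{DM}}
\newcommand{\Real}{\operatorname{Re}}
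\newcommand{\res}{\operatorname{res}}
\newcommand{\dlog}{\operatorname{dlog}}

\begin{document}

\title{Mod $p$ cohomology of abelian varieties at the generic point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{12G05, 14C25, 14F42, 14K22, 14L15, 19D45}
\keywords{Galois cohomology, coniveau, abelian variety, motive, Steenrod power, valued field}

\begin{abstract}
We show that the restriction map $H^i(A,\bZ/p)\to H^i(\bC(A),\bZ/p)$ is non-zero for every complex abelian variety $A$ of dimension $\geqslant i$ if and only if $i\leqslant p$. In particular, for every prime $p$ there is a smooth projective variety with a non-zero holomorphic form of degree $p+1$, all of whose mod $p$ cohomology in that degree is supported on a divisor. The examples are powers of elliptic curves with complex multiplication.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth connected projective variety over $\bC$ and $p$ be a prime. The Galois cohomology group $H^i(\bC(X),\bZ/p)$ is the direct limit of the groups $H^i(U,\bZ/p)$, as $U$ ranges over the dense Zariski open subsets of $X$. This paper is about the restriction map
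\[ \res^i_{X,p}\colon H^i(X,\bZ/p)\longrightarrow H^i(\bC(X),\bZ/p). \]
Its kernel consists of the classes supported on a divisor. Its image is the stable cohomology of $X$ in the sense of Bogomolov~\cite{bogomolov}.

With rational coefficients, Hodge theory shows that the restriction map is non-zero as soon as $X$ carries a non-zero holomorphic $i$-form. This tells us nothing modulo $p$, because an integral class of infinite order may become divisible by $p$ on an open subset. The basic problem is thus to decide whether the implication
\begin{equation}\label{e.problem}
H^0(X,\Omega^i_X)\neq 0\quad\Longrightarrow\quad \res^i_{X,p}\neq 0
\end{equation}
holds. It does for $i\leqslant 2$, by the Lefschetz theorem on $(1,1)$-classes.

For $i\geqslant 3$ the main results to date depend on the reduction of $X$ at $p$. Bloch and Esnault~\cite[Theorem 1.2]{bloch-esnault} treated varieties with good ordinary reduction, under a further hypothesis which always holds for abelian varieties. Farb, Kisin and Wolfson~\cite[Theorem 4]{fkw} used prismatic cohomology to show that the rank of $\res^i_{X,p}$ is at least $\dim H^0(X,\Omega_X^i)$ if $X$ has unramified good reduction at $p$ and $i<p-2$. For abelian varieties they can also allow $i=p-2$. Very general products of elliptic curves were treated by Gabber; see the appendix to~\cite{ct}. These theorems underlie the examples of infinite Chow groups modulo $p$ in~\cite{schoen,totaro,scavia} and the lower bounds on essential dimension in~\cite{fkw}. They leave open whether any condition on $p$ is needed in~\eqref{e.problem}, even for a product of elliptic curves.

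We show that~\eqref{e.problem} fails for every prime $p$, and we find its exact range of validity for abelian varieties.

\begin{theorem}\label{thm.main}
Let $p$ be a prime and $1\leqslant i\leqslant g$ be integers. The following are equivalent:

\smallskip
(1) $\res^i_{A,p}\neq 0$ for every complex abelian variety $A$ of dimension $g$.

\smallskip
(2) $i\leqslant p$.
\end{theorem}

Theorem~\ref{thm.main} is a combination of Theorems~\ref{thm.vanishing} and~\ref{thm.nonvanishing} below. Their proofs are independent of each other.

\subsection*{Classes that vanish at the generic point}
Let $E$ be a complex elliptic curve. We will say that $p$ is \emph{inert for $E$} if $\End(E)/p$ is a field with $p^2$ elements. For example, the primes $p\equiv 2 \pmod 3$ are inert for the Fermat cubic. Given finitely many primes, there is an imaginary quadratic field in which all of them are inert, and hence an elliptic curve for which all of them are inert.

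\begin{theorem}\label{thm.vanishing}
Assume that $p$ is inert for $E$. Then $\res^i_{E^g,p}=0$ for every $g\geqslant 1$ and every $i>p$.
\end{theorem}

The smallest case is the cube of the Fermat cubic, with $p=2$ and $i=3$. We are not aware of any earlier counterexample to~\eqref{e.problem}. Since the Fermat cubic has unramified good reduction away from $3$, we also see that an upper bound on $i$ in terms of $p$ cannot be avoided in the theorem of Farb, Kisin and Wolfson. In higher degrees the failure of~\eqref{e.problem} becomes more pronounced.

\begin{corollary}\label{cor.divisible}
(a) If $p$ is inert for $E$, then every class in $H^i(E^g,\bZ/p)$ is supported on a closed subset of codimension $\geqslant \lfloor i/(p+1)\rfloor$.

\smallskip
(b) Let $n\geqslant 2$. Assume that for every prime power $p^r>1$ dividing $n$, the prime $p$ is inert for $E$ and $i\geqslant r(p+1)$. Then there is a dense open subset $U\subset E^g$ such that the image of $H^i(E^g,\bZ)$ in $H^i(U,\bZ)$ is contained in $n\,H^i(U,\bZ)$.
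\end{corollary}

The proof of Theorem~\ref{thm.vanishing} takes place in the category of motives with coefficients in $\bF_{p^2}$. There the middle part of the motive of $E$ splits as $N\oplus N'$, and both summands are invertible. Invertibility allows us to run Steenrod's construction of the reduced powers~\cite{steenrod} with $N$ in place of the coefficient ring. The outcome is a morphism $N'[p-1]\to N^{\otimes p}$, which behaves like a partial Hasse invariant; see Proposition~\ref{prop.hasse}. A link between Frobenius twists and $p$-th powers, coming from power operations, is also at the heart of Petrov's work~\cite{petrov} on the de Rham complex in characteristic $p$. We will not use his results.

\subsection*{Classes that survive}
In degrees $i\leqslant p$ we remove every hypothesis on the reduction of an abelian variety.

\begin{theorem}\label{thm.nonvanishing}
Let $A$ be a complex abelian variety of dimension $g$, and let $1\leqslant i\leqslant g$.

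\smallskip
(a) If $i<p$, then $\res^i_{A,p}$ has rank at least $\binom{g}{i}=\dim H^0(A,\Omega^i_A)$.

\smallskip
(b) If $i=p$, then $\res^i_{A,p}\neq 0$.
\end{theorem}

Thus the reduction of $A$ may be bad, and the field of definition may be arbitrarily ramified at $p$. The degrees $i=p-1$ and $i=p$ lie outside the range of~\cite{fkw} even for unramified good reduction. For related results in degree $2$, on varieties with good but possibly ramified reduction, see~\cite{anp}.

Combining the two theorems, we can compute the stable cohomology of $E^g$ at an inert prime.

\begin{corollary}\label{cor.exact}
Assume that $p$ is inert for $E$. Then the rank of $\res^i_{E^g,p}$ is $2\binom{g}{i}$ if $1\leqslant i\leqslant p$, and $0$ if $i>p$.
\end{corollary}

To prove Theorem~\ref{thm.nonvanishing} we follow Bloch and Esnault in testing cohomology classes at a $p$-adic valuation of the function field, by means of the results of Bloch and Kato~\cite{bloch-kato}. A symbol is detected by its logarithmic differential form, provided that this form is not too divisible. The divisibility is governed by the cokernel of the Hodge--Tate map, which is killed by $p^{1/(p-1)}$ by a theorem of Fargues; see~\cite{fargues}. To reach the degrees $p-1$ and $p$ we need a strict form of this bound. We prove it directly in Section~\ref{sect.hodge-tate}.

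\section{Notation and preliminaries}\label{sect.prel}

Throughout the paper $p$ will be a prime, $\Lambda$ will be the field $\bF_{p^2}$, and $\Gamma$ will be the cyclic group of order $p$. Cohomology of a complex variety means singular cohomology, which we identify with \'etale cohomology when the coefficients are finite. We write $C_*(Y)$ for the singular chain complex of a space $Y$ with coefficients in $\Lambda$, viewed as an object of the derived $\infty$-category $D(\Lambda)$. The Frobenius automorphism of $\Lambda$ induces a semilinear involution $\varphi$ of $H^*(Y,\Lambda)=H^*(Y,\bF_p)\otimes\Lambda$.

\subsection{Motives}\label{sect.motives}
Let $\DM$ be Voevodsky's category of motives over $\bC$ with coefficients in $\Lambda$. We regard it as a presentable stable $\Lambda$-linear symmetric monoidal $\infty$-category, with unit object $\Lambda$. We will use the following standard facts; see~\cite{voevodsky,mvw,cd-book}.

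\smallskip
(M1) There is a symmetric monoidal functor $X\mapsto M(X)$ from smooth varieties to $\DM$. The group $\Hom(M(X),\Lambda(n)[j])$ is the motivic cohomology group $H^{j,n}(X,\Lambda)$. The group $H^{j,0}(\Spec\bC,\Lambda)$ is $\Lambda$ for $j=0$, and is $0$ otherwise. If $j>n$, then every class in $H^{j,n}(X,\Lambda)$ vanishes on a dense open subset of $X$, because $H^{j,n}$ of a field is zero.

\smallskip
(M2) The tensor category of covariant Chow motives with coefficients in $\Lambda$ embeds fully faithfully in the homotopy category of $\DM$, compatibly with $M$. The Lefschetz motive $\bL=\Lambda(1)[2]$ is invertible in $\DM$.

\smallskip
(M3) There is a $\Lambda$-linear, colimit preserving, symmetric monoidal functor $\Real\colon \DM\to D(\Lambda)$ and an equivalence of symmetric monoidal functors $\Real M(X)\simeq C_*(X(\bC))$. As our coefficients are finite, one may take $\Real$ to be the \'etale realization~\cite{cd-etale}. We fix an isomorphism $\Real\Lambda(1)\simeq\Lambda$.

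\smallskip
We will say that a class in $H^j(X,\Lambda)$ \emph{has weight $n$} if it is the realization of an element of $H^{j,n}(X,\Lambda)$. By (M1),
\begin{equation}\label{e.weight}
\text{a class of degree $j$ and weight $n<j$ vanishes on a dense open subset of $X$.}
\end{equation}

\subsection{Steenrod's construction}\label{sect.steenrod}
The $p$-th tensor power of an object of a symmetric monoidal $\infty$-category carries an action of $\Gamma$ by cyclic permutations. This action is functorial, and it is preserved by symmetric monoidal functors. We record two observations which apply both to $\DM$ and to $D(\Lambda)$.

\smallskip
(S1) Suppose the space of automorphisms of an object $Z$ is the discrete group $\Lambda^*$. Since $|\Lambda^*|$ is prime to $p$, the space of pointed maps $B\Gamma\to B\Lambda^*$ is contractible. Hence every action of $\Gamma$ on $Z$ is trivial, and its trivialization is unique.

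\smallskip
(S2) An equivariant morphism $Z\to Z'$ between objects with trivial $\Gamma$-action is the same as a morphism $Z\otimes C_*(B\Gamma)\to Z'$.

\smallskip
Let $Y$ be a space and $y\in H^1(Y,\Lambda)$. View $y$ as a morphism $C_*(Y)\to\Lambda[1]$. The diagonal of $Y$ gives an equivariant morphism
\[ C_*(Y)\longrightarrow C_*(Y)^{\otimes p}\xrightarrow{\ y^{\otimes p}\ }\Lambda[p]. \]
By (S1) and (S2), it defines a class $\cP(y)\in H^p(Y\times B\Gamma,\Lambda)$. Fix a generator $w$ of $H_{p-1}(B\Gamma,\bF_p)$. The slant product $\cP(y)/w$ lies in $H^1(Y,\Lambda)$.

\begin{lemma}\label{lem.steenrod}
There is a constant $c\in\bF_p^*$ such that $\cP(y)/w=c\,\varphi(y)$ for every $y\in H^1(Y,\Lambda)$.
\end{lemma}

\begin{proof}
For $y\in H^1(Y,\bF_p)$ this is the statement that $P^0$ (or $Sq^0$, if $p=2$) is the identity; see~\cite[Chapter VII, \S 6]{steenrod}. Clearly $\cP(\lambda y)=\lambda^p\cP(y)$ for $\lambda\in\Lambda$. It remains to note that $\cP$ is additive. Indeed, $\Gamma$ permutes the mixed terms of $(y_1+y_2)^{\otimes p}$ freely, so $\cP(y_1+y_2)-\cP(y_1)-\cP(y_2)$ is a transfer from the trivial subgroup. The transfer $H^*(Y,\Lambda)\to H^*(Y\times B\Gamma,\Lambda)$ is zero, since restriction is surjective and restriction followed by transfer is multiplication by $p$.
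\end{proof}

\subsection{Milnor $K$-theory of a complete field}\label{sect.bk}
Let $(K,v)$ be a complete discretely valued field of characteristic $0$, with valuation ring $R$, uniformizer $\pi$ and residue field $\kappa$ of characteristic $p$. Set
\[ e=v(p)\quad\text{and}\quad e'=\frac{pe}{p-1}. \]
We write $K_q$ for the Milnor $K$-group $K_q(K)$. For $m\geqslant 1$ let $U^mK_q$ be the subgroup generated by the symbols $\{1+\pi^mf,b_2,\dots,b_q\}$, where $f\in R$ and $b_j\in K^*$. Let $Z^j\subset\Omega^j_\kappa$ be the group of closed forms. The following results are due to Bloch and Kato~\cite[\S\S 4--5]{bloch-kato}.

\smallskip
(K1) $U^mK_q\cdot U^nK_r\subset U^{m+n}K_{q+r}$.

\smallskip
(K2) For $q\geqslant 2$ there is a surjective homomorphism $\rho_m\colon\Omega_\kappa^{q-1}\oplus\Omega_\kappa^{q-2}\to U^mK_q/U^{m+1}K_q$ given by
\begin{align*}
(\bar f\dlog\bar b_1\wedge\dots\wedge\dlog\bar b_{q-1},\,0)&\mapsto\{1+\pi^mf,b_1,\dots,b_{q-1}\},\\
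(0,\,\bar f\dlog\bar b_1\wedge\dots\wedge\dlog\bar b_{q-2})&\mapsto\{1+\pi^mf,b_1,\dots,b_{q-2},\pi\}
\end{align*}
for $f\in R$ and $b_j\in R^*$. Here the bar denotes the residue class.

\smallskip
(K3) Let $m<e'$, and let $\bar\rho_m$ be the composition of $\rho_m$ with the projection to
\[ (U^mK_q+pK_q)/(U^{m+1}K_q+pK_q). \]
If $p\nmid m$, then $\bar\rho_m$ is injective on $\Omega^{q-1}_\kappa$. If $p\mid m$, then the kernel of $\bar\rho_m$ is $Z^{q-1}\oplus Z^{q-2}$.

\smallskip
(K4) The Galois symbol $K_q/p\to H^q(K,\mu_p^{\otimes q})$ is an isomorphism.

\section{The motive of $E$ at an inert prime}\label{sect.motive-of-E}

Let $E$ be an elliptic curve for which $p$ is inert. The origin of $E$ determines a decomposition of Chow motives
\[ M(E)=\Lambda\oplus M_1\oplus\bL,\quad\text{where}\quad\End(M_1)=\End(E)\otimes\Lambda; \]
see~\cite[\S 3]{scholl}. By our assumption, $\End(E)\otimes\Lambda\simeq\Lambda\times\Lambda$. Hence
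\[ M_1=N\oplus N',\quad\text{with}\quad\End(N)=\End(N')=\Lambda. \]

The group $H^1(E,\bF_p)$ is a one-dimensional vector space over the field $\End(E)/p$. Therefore $H^1(E,\Lambda)$ is the sum of two eigenlines, on which $\End(E)$ acts through the two isomorphisms $\End(E)/p\to\Lambda$. The involution $\varphi$ interchanges these lines. In particular, $\Real N\simeq\Real N'\simeq\Lambda[1]$. Let $x\in H^1(E,\Lambda)$ be a generator of the line which corresponds to $N$, and set
\[ x'=\varphi(x). \]
We identify $\Real N$ and $\Real N'$ with $\Lambda[1]$ in such a way that $x$ and $x'$ are the realizations of the projections $M(E)\to N$ and $M(E)\to N'$.

\begin{lemma}\label{lem.invertible}
$N\otimes N'\simeq\bL$. In particular, $N$ is invertible in $\DM$.
\end{lemma}

\begin{proof}
Let $q\colon E^2\to S=\Sym^2E$ be the quotient by the involution $\sigma$ which interchanges the factors. Then $q^*q_*=1+\sigma$ as endomorphisms of the Chow motive $M(E^2)=M(E)\otimes M(E)$. Since $\sigma$ carries the summand $N\otimes N'$ to the summand $N'\otimes N$, the composition
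\[ N\otimes N'\longrightarrow M(E^2)\xrightarrow{\ q_*\ }M(S)\xrightarrow{\ q^*\ }M(E^2)\longrightarrow N\otimes N' \]
is the identity. Thus $N\otimes N'$ is a direct summand of $M(S)$.

The addition map $S\to E$ is the projectivization of a vector bundle of rank $2$. Consequently,
\[ M(S)\simeq\Lambda\oplus N\oplus N'\oplus\bL\oplus\bL\oplus(N\otimes\bL)\oplus(N'\otimes\bL)\oplus\bL^{\otimes 2}. \]
Each of the eight summands has endomorphism ring $\Lambda$. By the Krull--Schmidt theorem~\cite[Chapter I, \S 3]{bass}, $N\otimes N'$ is isomorphic to the sum of some of them. Their realizations are $\Lambda[j]$ with $j=0,1,1,2,2,3,3,4$, respectively, whereas $\Real(N\otimes N')\simeq\Lambda[2]$. The only possibility is $N\otimes N'\simeq\bL$.
\end{proof}

The next proposition is the main step in the proof of Theorem~\ref{thm.vanishing}.

\begin{proposition}\label{prop.hasse}
There is a morphism $h\colon N'[p-1]\to N^{\otimes p}$ in $\DM$ whose realization is an isomorphism.
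\end{proposition}

\begin{proof}
The diagonal $E\to E^p$ is $\Gamma$-equivariant for the trivial action on $E$. Composing with the $p$-th tensor power of the projection $M(E)\to N$, we obtain an equivariant morphism
\begin{equation}\label{e.equivariant}
M(E)\longrightarrow M(E)^{\otimes p}\longrightarrow N^{\otimes p}.
\end{equation}

By Lemma~\ref{lem.invertible}, $N^{\otimes p}$ is invertible. Hence its space of endomorphisms is that of the unit object. The $j$-th homotopy group of this space is $H^{-j,0}(\Spec\bC,\Lambda)$, so by (M1) the space is discrete and equal to $\Lambda$. Now (S1) tells us that the action of $\Gamma$ on $N^{\otimes p}$ is trivial. By (S2) we may view~\eqref{e.equivariant} as a morphism
\begin{equation}\label{e.total}
M(E)\otimes C_*(B\Gamma)\longrightarrow N^{\otimes p}.
\end{equation}

By (M3), the realization of~\eqref{e.equivariant} is the equivariant morphism which defines $\cP(x)$. The uniqueness assertion in (S1) shows that $\Real$ carries the trivialization of the action on $N^{\otimes p}$ to the trivialization of the action on $\Lambda[p]$. Therefore the realization of~\eqref{e.total} is $\cP(x)$.

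Restricting~\eqref{e.total} along $w\colon\Lambda[p-1]\to C_*(B\Gamma)$, we obtain a morphism $M(E)[p-1]\to N^{\otimes p}$. Its realization is the class $\pm\cP(x)/w\in H^1(E,\Lambda)$, which is $\pm cx'$ by Lemma~\ref{lem.steenrod}. Since $x'$ restricts to an isomorphism $\Real N'\to\Lambda[1]$, we can take $h$ to be the restriction of this morphism to the summand $N'[p-1]$.
\end{proof}

\begin{corollary}\label{cor.weights}
(a) The class $x\times x'\in H^2(E^2,\Lambda)$ has weight $1$.

\smallskip
(b) The classes $x\times\dots\times x$ and $x'\times\dots\times x'$ in $H^{p+1}(E^{p+1},\Lambda)$ have weight $p$.
\end{corollary}

\begin{proof}
(a) The composition $M(E^2)\to N\otimes N'\simeq\Lambda(1)[2]$ realizes to a non-zero multiple of $x\times x'$.

\smallskip
(b) Tensoring $h$ with $N'^{\otimes p}$ and applying Lemma~\ref{lem.invertible}, we obtain a morphism
\[ N'^{\otimes(p+1)}[p-1]\longrightarrow(N\otimes N')^{\otimes p}\simeq\Lambda(p)[2p]. \]
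After a shift it becomes a morphism $N'^{\otimes(p+1)}\to\Lambda(p)[p+1]$, whose realization is an isomorphism. Its composition with the projection $M(E^{p+1})\to N'^{\otimes(p+1)}$ is an element of $H^{p+1,p}(E^{p+1},\Lambda)$ which realizes to a non-zero multiple of $x'\times\dots\times x'$. The assertion about $x$ follows on interchanging the roles of $N$ and $N'$.
\end{proof}

\section{Proof of Theorem~\ref{thm.vanishing} and Corollary~\ref{cor.divisible}}\label{sect.vanishing}

\begin{proof}[Proof of Theorem~\ref{thm.vanishing}]
We may extend the coefficients from $\bF_p$ to $\Lambda$. Let $x_j,x_j'\in H^1(E^g,\Lambda)$ be the pull-backs of $x,x'$ under the $j$-th projection $\operatorname{pr}_j\colon E^g\to E$. Then $H^*(E^g,\Lambda)$ is the exterior algebra on $x_1,x_1',\dots,x_g,x_g'$. Let $\alpha$ be a monomial of degree $i>p$ in these generators. There are two cases.

\smallskip
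Case 1. The monomial $\alpha$ is divisible by $x_jx_l'$ for some $j$ and $l$, possibly equal. This factor is the pull-back of $x\times x'$ under $(\operatorname{pr}_j,\operatorname{pr}_l)\colon E^g\to E^2$. It has degree $2$ and weight $1$ by Corollary~\ref{cor.weights}(a).

\smallskip
Case 2. The monomial $\alpha$ involves only the $x_j$ or only the $x'_j$. Then it is divisible by the pull-back of one of the classes in Corollary~\ref{cor.weights}(b) under a projection $E^g\to E^{p+1}$. This factor has degree $p+1$ and weight $p$.

\smallskip
In both cases~\eqref{e.weight} shows that $\alpha$ vanishes on a dense open subset of $E^g$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.divisible}]
The cohomology ring of $E^g$, with coefficients in $\bZ$ or $\bZ/p$, is generated in degree $1$. Thus if $i\geqslant r(p+1)$, then every class of degree $i$ is a sum of products $\alpha_1\cdots\alpha_r\beta$, where each $\alpha_j$ has degree $p+1$.

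\smallskip
(a) By Theorem~\ref{thm.vanishing}, each $\alpha_j$ is supported on a divisor $D_j$. Translations act trivially on cohomology, so $\alpha_j$ is also supported on every translate of $D_j$. General translates of $D_1,\dots,D_r$ meet in codimension $\geqslant r$, and the product is supported on their intersection.

\smallskip
(b) Choose $U$ so that $H^{p+1}(E^g,\bZ/p)\to H^{p+1}(U,\bZ/p)$ is zero for every prime $p$ dividing $n$. By the long exact sequence of $0\to\bZ\to\bZ\to\bZ/p\to 0$, each integral class $\alpha_j$ becomes divisible by $p$ on $U$. Hence every class in $H^i(E^g,\bZ)$ becomes divisible on $U$ by each prime power dividing $n$, and therefore by $n$.
\end{proof}

\section{A strict bound on the Hodge--Tate map}\label{sect.hodge-tate}

We now turn to Theorem~\ref{thm.nonvanishing}. In this section and the next, $L$ will be a finite extension of $\bQ_p$ containing $\mu_{2p}$. We denote its ring of integers by $\cO$, a uniformizer by $\pi$, the residue field by $k$ and the normalized valuation by $v$. As before, $e=v(p)$.

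\begin{lemma}\label{lem.additive}
Let $\cH$ be a finite flat commutative group scheme over $\cO$ which is killed by $p$ and has constant generic fibre. Let $f\in\cO[\cH]$ be a function whose reduction $\bar f$ is a non-zero homomorphism $\cH_k\to\bG_a$. Then
\[ \min_{Q\in\cH(\cO)}v(f(Q))<\frac{e}{p-1}. \]
\end{lemma}

\begin{proof}
Denote the minimum by $\mu$. We argue by induction on the order of $\cH$.

Every point of $\cH_k$ is the reduction of an element of $\cH(\cO)$. If $\bar f$ is non-zero at one of these points, then $\mu=0$. Otherwise $\bar f$ is non-zero on the identity component of $\cH_k$, because it is additive and every component is a translate of the identity component. We may therefore assume that $\cH$ is connected.

Let $I\subset\cO[\cH]$ be the augmentation ideal. Choose $y\in I$ and $P\in\cH(\cO)$ so that $r=v(y(P))$ is as small as possible. Then $0<r<\infty$. The coproduct of $y$ lies in $y\otimes 1+1\otimes y+I\otimes I$, and so
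\[ y(Q+Q')\equiv y(Q)+y(Q')\pmod{\pi^{2r}}\quad\text{for all }Q,Q'\in\cH(\cO). \]
Consequently, on each coset of $\langle P\rangle$ in $\cH(\cO)$ the function $y/\pi^r$ takes $p$ values in $\cO$ which are distinct modulo $\pi$.

Let $C\subset\cH$ be the schematic closure of $\langle P\rangle$. By the classification of Oort and Tate~\cite{oort-tate}, $\cO[C]=\cO[t]/(t^p-at)$, where $t$ generates the augmentation ideal and $v(a)\leqslant e$, with equality if and only if $C$ is of multiplicative type. Since $I$ maps onto the ideal $(t)$, we have $v(t(P))=r$. Hence
\[ (p-1)r=v(a), \]
and $y|_C$ is the product of $t$ and a unit of the local ring $\cO[C]$. In particular, $k[C_k]=k[y]/(y^p)$. By Nakayama's lemma, $1,y,\dots,y^{p-1}$ is a basis of $\cO[\cH]$ over the local ring $\cO[\cH/C]$. Write
\[ f=f_0+f_1y+\dots+f_{p-1}y^{p-1},\quad\text{where } f_j\in\cO[\cH/C]. \]
For $Q\in\cH(\cO)$, the polynomial $\sum_j\pi^{jr}f_j(Q)T^j$ takes values of valuation $\geqslant\mu$ at $p$ elements of $\cO$ which are distinct modulo $\pi$. Inverting a Vandermonde matrix, we find that
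\begin{equation}\label{e.vandermonde}
v(f_j(Q))+jr\geqslant\mu\quad\text{for every }j\text{ and every }Q\in\cH(\cO).
\end{equation}

\smallskip
Case 1. The restriction of $\bar f$ to $C_k$ is zero. Then $\bar f$ factors through $(\cH/C)_k$, so $\bar f=\bar f_0$. The map $\cH(\cO)\to(\cH/C)(\cO)$ is surjective. By the induction hypothesis, applied to $f_0$ on $\cH/C$, there is a $Q\in\cH(\cO)$ with $v(f_0(Q))<e/(p-1)$. Now use~\eqref{e.vandermonde} with $j=0$.

\smallskip
Case 2. The restriction of $\bar f$ to $C_k$ is non-zero. Then $C$ is not of multiplicative type, so $r<e/(p-1)$. Moreover, $C_k$ has prime order, so $\bar f$ embeds it in $\bG_a$. In other words, the reduction of $\sum_jf_j(0)y^j$ generates the $k$-algebra $k[y]/(y^p)$. This forces $f_1(0)$ to be a unit. Taking $j=1$ and $Q=0$ in~\eqref{e.vandermonde}, we conclude that $\mu\leqslant r<e/(p-1)$.
\end{proof}

Let $A$ be an abelian variety of dimension $g\geqslant 1$ over $L$. Assume that $A[p]$ is constant and that $A$ extends to a semi-abelian scheme $G$ over $\cO$, with connected fibres. Let $\cG\subset G[p]$ be the finite part of the quasi-finite flat group scheme $G[p]$; see~\cite[Expos\'e IX, \S 2]{sga7}. It is a finite flat open subgroup scheme, and it coincides with $G[p]$ modulo every power of $\pi$.

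Let $\omega\simeq\cO^g$ be the module of invariant $1$-forms on $G$. The cotangent module of $\cG$ at the origin is $\omega/p\omega$. The \emph{Hodge--Tate map} sends a character $\chi\colon\cG\to\mu_p$ to
\[ \eta_\chi=\chi^*(dt/t)\in\omega/p\omega. \]
Let $\omega'\subset\omega$ be the preimage of the $\cO$-span of all the $\eta_\chi$. We define integers $0\leqslant\lambda_1\leqslant\dots\leqslant\lambda_g$ by
\begin{equation}\label{e.lambda}
\omega/\omega'\simeq\cO/\pi^{\lambda_1}\oplus\dots\oplus\cO/\pi^{\lambda_g}.
\end{equation}

\begin{proposition}\label{prop.strict}
$\lambda_g<e/(p-1)$.
\end{proposition}

\begin{proof}
Choose a linear form $\partial\colon\omega\to\cO$ such that $\partial(\omega)=\cO$ and $\partial(\omega')=\pi^{\lambda_g}\cO$. Modulo $p$, we may view $\partial$ as a tangent vector to $\cG$, that is, as a point $s\in\cG((\cO/p)[\epsilon])$ which is trivial modulo $\epsilon$. Here $\epsilon^2=0$. For every character $\chi$ we have
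\begin{equation}\label{e.tangent}
\chi(s)=1+\epsilon\,\partial(\eta_\chi).
\end{equation}

Let $\cH$ be the Cartier dual of $\cG$. Its generic fibre is constant, and $\cH(\cO)=\Hom(\cG,\mu_p)$. By duality, $s$ is a character of $\cH$ over $(\cO/p)[\epsilon]$. It has the form $1+\epsilon f$ for some homomorphism $f\colon\cH_{\cO/p}\to\bG_a$, and $f(\chi)=\partial(\eta_\chi)$ by~\eqref{e.tangent}. Since $\partial$ is non-zero modulo $\pi$, so is $f$. Lift $f$ to a function on $\cH$ and apply Lemma~\ref{lem.additive}. As $e/(p-1)\leqslant e$, we obtain an element of $\omega'$ on which $\partial$ takes a value of valuation $<e/(p-1)$.
\end{proof}

\section{Symbols and logarithmic forms}\label{sect.symbols}

We keep the notation of the previous section. Let $\xi$ be the generic point of the special fibre $G_k$, and let $R$ be the completion of the local ring of $G$ at $\xi$. Since $G$ is smooth over $\cO$, this is a discrete valuation ring with uniformizer $\pi$ and residue field $\kappa=k(G_k)$. Its field of fractions $K$ contains $L(A)$. We will apply the results of Section~\ref{sect.bk} to $K$.

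Set $\omega_R=R\otimes_\cO\omega$ and $\omega'_R=R\otimes_\cO\omega'$. The invariant vector fields on $G$ extend to continuous derivations of $R$. Together they give an $\cO$-linear derivation $d\colon R\to\omega_R$. Its reduction modulo $\pi$ is the usual differential $\kappa\to\Omega^1_\kappa$, whose kernel is $\kappa^p$. Since $d\pi=0$, the form $\dlog b=db/b$ lies in $\omega_R$ for every $b\in K^*$. We thus obtain a homomorphism
\[ \dlog\colon K_q\longrightarrow\textstyle\bigwedge^q\omega_R,\qquad\{b_1,\dots,b_q\}\mapsto\dlog b_1\wedge\dots\wedge\dlog b_q. \]
For $\theta\in\bigwedge^q\omega_R$ we write $v(\theta)$ for the supremum of the integers $m$ such that $\theta\in\pi^m\bigwedge^q\omega_R$. Clearly
\begin{equation}\label{e.obvious}
v(\dlog\gamma)\geqslant m\ \text{ if }\gamma\in U^mK_q,\quad\text{and}\quad v(\dlog\gamma)\geqslant e\ \text{ if }\gamma\in pK_q.
\end{equation}
The second inequality can be improved when $\gamma$ lies deep in the filtration.

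\begin{lemma}\label{lem.deep}
Let $q\geqslant 2$, $n\geqslant 1$ and $\gamma\in U^nK_q\cap pK_q$. Then
\[ v(\dlog\gamma)\geqslant\min\{e+n/p,\ e'\}. \]
\end{lemma}

\begin{proof}
It is enough to prove the following.

\smallskip
{\bf Claim:} Let $1\leqslant m<e'$ and $\gamma\in U^mK_q\cap pK_q$. Then there is a $\delta\in pK_q$ such that $\gamma-\delta\in U^{m+1}K_q$ and $v(\dlog\delta)\geqslant e+m/p$.

\smallskip
Indeed, $\gamma-\delta$ lies in $pK_q$ again. Starting with $m=n$, we can apply the Claim repeatedly until we reach some $U^mK_q$ with $m\geqslant e'$, and then use~\eqref{e.obvious}.

To prove the Claim, we will use the Steinberg relation in the form
\begin{equation}\label{e.steinberg}
\{1+\pi^mf,\,-\pi^mf\}=0\quad\text{for }f\in R^*.
\end{equation}

\smallskip
Case 1. $p\nmid m$. The group $U^mK_q/U^{m+1}K_q$ is killed by $p$, by (K2). Hence~\eqref{e.steinberg} shows that $\rho_m(\Omega^{q-2}_\kappa)\subset\rho_m(\Omega^{q-1}_\kappa)$. Thus the class of $\gamma$ is $\rho_m(\theta,0)$ for some $\theta\in\Omega_\kappa^{q-1}$. By (K3), $\theta=0$, and we may take $\delta=0$.

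\smallskip
Case 2. $p\mid m$. By (K2) and (K3), the class of $\gamma$ lies in $\rho_m(Z^{q-1}\oplus Z^{q-2})$. By the Cartier isomorphism, $Z^j$ is additively generated by forms of two kinds,
\[ \bar f^p\dlog\bar b_1\wedge\dots\wedge\dlog\bar b_j\quad\text{and}\quad\bar f\dlog\bar f\wedge\dlog\bar b_2\wedge\dots\wedge\dlog\bar b_j, \]
where $f$ and the $b_l$ are units; the second kind occurs only for $j\geqslant 1$. It suffices to represent the image of each such form under $\rho_m$ by an element $\delta\in U^mK_q\cap pK_q$ with $v(\dlog\delta)\geqslant e+m/p$.

Since $m<e'$, we have $(1+\pi^{m/p}f)^p\equiv 1+\pi^mf^p\pmod{\pi^{m+1}}$. So for a form of the first kind we can take $\delta=p\,\{1+\pi^{m/p}f,\dots\}$. For a form of the second kind we take
\[ \delta=\{1+\pi^mf,f,\dots\}=-\{1+\pi^mf,-\pi^m,\dots\}, \]
where the equality comes from~\eqref{e.steinberg}. Here $-\pi^m$ is a $p$-th power in $L$, because $p\mid m$ and $\mu_{2p}\subset L$. Hence $\delta\in pK_q$ and $\dlog\delta=0$.
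\end{proof}

Next we produce the units to which Lemma~\ref{lem.deep} will be applied. Set $T=\Hom(A[p],\mu_p)$. Pushing out the $A[p]$-torsor $[p]\colon A\to A$ defines a homomorphism
\begin{equation}\label{e.T}
T\longrightarrow H^1(A,\mu_p).
\end{equation}

\begin{lemma}\label{lem.kummer}
For every character $\chi\colon\cG\to\mu_p$ there is a unit $u\in R^*$ such that

\smallskip
(a) the class of $u$ in $H^1(K,\mu_p)$ lies in the image of $T$,

\smallskip
(b) $\dlog u\equiv\eta_\chi\pmod{p\,\omega_R}$, and

\smallskip
(c) $u\equiv 1\pmod{\pi^{\lambda_1}}$.
\end{lemma}

\begin{proof}
Modulo every power of $\pi$, the morphism $[p]\colon G\to G$ is a $\cG$-torsor, and $\xi$ is the only point lying over $\xi$. Passing to the limit, we see that $\iota=[p]^*\colon R\to R$ defines a $\cG$-torsor over $R$. Note that $\iota$ is $\cO$-linear and preserves the valuation. The push-out of this torsor along $\chi$ is a $\mu_p$-torsor over a local ring, so it is obtained by extracting a $p$-th root of a unit $u$. Thus there is a $z\in R^*$ such that $z^p=\iota(u)$, and such that translation by a point $s$ of $\cG$ multiplies $z$ by $\chi(s)$. We will show that $u$ satisfies (a) and (b), and then adjust it to satisfy (c).

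\smallskip
(a) The generic fibre of our $\cG$-torsor maps equivariantly to the $A[p]$-torsor $[p]\colon A\to A$. Hence the class of $u$ is the image of any element of $T$ which extends $\chi$.

\smallskip
(b) Let $\partial$ be an invariant vector field on $G$, and let $s\in\cG((\cO/p)[\epsilon])$ be the corresponding point. Translation by $s$ sends $z$ to $z+\epsilon\,\partial z$. By~\eqref{e.tangent},
\[ \partial z/z\equiv\partial(\eta_\chi)\pmod p. \]
On the other hand, $\partial\circ\iota=p\,\iota\circ\partial$. Applying $\partial$ to the equation $z^p=\iota(u)$ and cancelling $p$, we obtain $\partial z/z=\iota(\partial u/u)$. Therefore $\partial u/u\equiv\partial(\eta_\chi)\pmod p$ for every $\partial$, which is (b).

\smallskip
(c) We may assume that $\lambda_1>0$. Properties (a) and (b), and the existence of a $p$-th root $z$ of $\iota(u)$, are not affected if we multiply $u$ by the $p$-th power of a unit. By (b), $v(\dlog u)\geqslant\lambda_1$. In particular $d\bar u=0$, so $\bar u\in\kappa^p$, and we may assume that $u\equiv 1\pmod\pi$.

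Suppose that $u=1+\pi^mf$, where $f\in R^*$ and $0<m<\lambda_1$. Then $d\bar f=0$, so $\bar f=\bar b^p$ for some $b\in R^*$. By Proposition~\ref{prop.strict}, $m<e'$. Hence the equation $z^p=\iota(u)$ implies that $m=p\,v(z-1)$, and $p$ divides $m$. Dividing $u$ by $(1+\pi^{m/p}b)^p$ increases $m$. After finitely many such steps we reach $m\geqslant\lambda_1$.
\end{proof}

\section{Proof of Theorem~\ref{thm.nonvanishing} and Corollary~\ref{cor.exact}}\label{sect.nonvanishing}

\begin{proof}[Proof of Theorem~\ref{thm.nonvanishing}]
The statement only involves \'etale cohomology. Choosing an isomorphism of fields $\bC\simeq\overline{\bQ}_p$, we may therefore assume that $A$ is defined over a finite extension $L$ of $\bQ_p$ and replace $\bC$ by $\overline{L}$. After enlarging $L$, we may assume that $\mu_{2p}\subset L$, that $A[p]$ is constant and that $A$ has semi-abelian reduction~\cite[Expos\'e IX]{sga7}. These conditions persist if $L$ is enlarged further.

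The map~\eqref{e.T} and the cup product give homomorphisms
\[ T^{\otimes i}\longrightarrow H^i(L(A),\mu_p^{\otimes i})\longrightarrow H^i(\overline{L}(A),\mu_p^{\otimes i}). \]
Since $T^{\otimes i}$ is finite, we may enlarge $L$ so that the first map has the same kernel as the composition. The composition factors through $H^i(A_{\overline{L}},\mu_p^{\otimes i})$. Now let $K\supset L(A)$ be the field of Section~\ref{sect.symbols}. We conclude that the rank of $\res^i_{A,p}$ is at least the rank of
\begin{equation}\label{e.local}
T^{\otimes i}\longrightarrow H^i(K,\mu_p^{\otimes i})\simeq K_i/p,
\end{equation}
where the isomorphism is (K4).

By Proposition~\ref{prop.strict}, $\lambda_g<e$, and so $p\,\omega\subset\pi\omega'$. Hence there are characters $\chi_1,\dots,\chi_g$ of $\cG$ such that the $\eta_{\chi_j}$ form a basis of $\omega'/\pi\omega'$. Let $u_1,\dots,u_g\in R^*$ be the corresponding units from Lemma~\ref{lem.kummer}. By part (b) of that lemma and Nakayama's lemma, $\dlog u_1,\dots,\dlog u_g$ is a basis of $\omega'_R$. For a subset $J=\{j_1<\dots<j_i\}$ of $\{1,\dots,g\}$ set
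\[ \gamma_J=\{u_{j_1},\dots,u_{j_i}\}\in K_i. \]
The class of $\gamma_J$ lies in the image of~\eqref{e.local}, by Lemma~\ref{lem.kummer}(a). The forms $\dlog\gamma_J$ are a basis of $\bigwedge^i\omega'_R$.

\smallskip
(a) If $i<p$, then $i\lambda_g<e$ by Proposition~\ref{prop.strict}. Consequently,
\[ p\textstyle\bigwedge^i\omega_R\subset\pi\bigwedge^i\omega'_R. \]
Suppose that $\sum_Ja_J\gamma_J\in pK_i$ for some integers $a_J$. Applying $\dlog$, we find that $\sum_Ja_J\dlog\gamma_J$ lies in $\pi\bigwedge^i\omega'_R$. Hence every $a_J$ is divisible by $p$. This shows that the $\binom{g}{i}$ symbols $\gamma_J$ are linearly independent in $K_i/p$.

\smallskip
(b) Now let $i=p$. By~\eqref{e.lambda}, the smallest valuation of an element of $\bigwedge^p\omega'_R$ is $\lambda_1+\dots+\lambda_p$. It is attained on some element of our basis, say $\dlog\gamma_J$. Proposition~\ref{prop.strict} yields
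\begin{equation}\label{e.final}
v(\dlog\gamma_J)=\lambda_1+\dots+\lambda_p<\min\{e+\lambda_1,\ e'\}.
\end{equation}
Assume that $\gamma_J\in pK_p$. If $\lambda_1=0$, then~\eqref{e.final} contradicts~\eqref{e.obvious}. If $\lambda_1>0$, then $\gamma_J\in U^{p\lambda_1}K_p$ by Lemma~\ref{lem.kummer}(c) and (K1), and~\eqref{e.final} contradicts Lemma~\ref{lem.deep} with $n=p\lambda_1$. Therefore $\gamma_J\neq 0$ in $K_p/p$.
\end{proof}

This completes the proof of Theorem~\ref{thm.main}: the implication (2) $\Longrightarrow$ (1) follows from Theorem~\ref{thm.nonvanishing}, and (1) $\Longrightarrow$ (2) follows from Theorem~\ref{thm.vanishing}.

\begin{proof}[Proof of Corollary~\ref{cor.exact}]
In view of Theorem~\ref{thm.vanishing}, we may assume that $1\leqslant i\leqslant\min\{p,g\}$. We extend the coefficients to $\Lambda$ and use the notation of Section~\ref{sect.vanishing}. By Case 1 in the proof of Theorem~\ref{thm.vanishing}, the image of the restriction map is spanned by the images of the $2\binom{g}{i}$ monomials
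\[ x_{j_1}\cdots x_{j_i}\quad\text{and}\quad x'_{j_1}\cdots x'_{j_i},\qquad j_1<\dots<j_i. \]
The restriction map commutes with $\varphi$ and with pull-back by isogenies of $E^g$. The involution $\varphi$ and the permutations of the factors of $E^g$ act transitively on these monomials, up to sign. By Theorem~\ref{thm.nonvanishing}, one of the monomials has non-zero image, and hence all of them do.

Finally, consider the isogenies $(a_1,\dots,a_g)$ of $E^g$, where each $a_j\in\End(E)$ is non-zero modulo $p$. They act on our monomials through pairwise distinct characters of $((\End(E)/p)^*)^g$. Therefore the images of the monomials are linearly independent.
\end{proof}

\section{Two remarks on the scope of Theorem~\ref{thm.main}}

\begin{remark}
Brosnan conjectured that the cover $[p]\colon A\to A$ is incompressible, that is, its essential dimension is $g=\dim A$. Farb, Kisin and Wolfson~\cite{fkw} proved this for large $p$ by showing that a characteristic class of the cover, of degree $g$, survives at the generic point. Koll\'ar and Zhuang~\cite{kollar-zhuang} then proved incompressibility for all $p$ by a different method.

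Every class in $H^*(A,\bZ/p)$ is a characteristic class of this cover. Thus Theorem~\ref{thm.nonvanishing} extends the argument of~\cite{fkw} to every abelian variety with $g\leqslant p$. Theorem~\ref{thm.vanishing} shows that it cannot be extended further: if $p$ is inert for $E$ and $g>p$, then the mod $p$ characteristic classes of $[p]\colon E^g\to E^g$ give only the lower bound $p$.
\end{remark}

\begin{remark}
Theorem~\ref{thm.vanishing} disproves~\eqref{e.problem} for every pair $(i,p)$ with $i>p$. For $3\leqslant i\leqslant p$ we have proved~\eqref{e.problem} only for abelian varieties, and our argument uses the group law in an essential way. We do not know whether~\eqref{e.problem} holds for all smooth projective varieties in this range. We also do not know whether the bound on the rank in Theorem~\ref{thm.nonvanishing}(a) remains true for $i=p<g$.
\end{remark}

\end{document}
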